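\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[lemma]{Remark}
\newtheorem{Examp}[lemma]{Example}
\newtheorem*{defn}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\be}{\beta}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bj}{\boldsymbol j}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\bz}{\boldsymbol z}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
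\newcommand{\sT}{\mathsf T}
\newcommand{\sX}{\mathsf X}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Polynomial congruences and simple modules]{Polynomial congruences and simple modules of symmetric groups with boundedly many columns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the simple modules $D^\mu$ of symmetric groups in characteristic $p$ whose labels have at most $k$ columns. For $k=2$, their characters are governed by linear conditions on the base $p$ digits of the column lengths. We prove that for general $k$ every polynomial congruence occurs. Given $f\in\Z[X_1,\dots,X_r]$, we construct partitions $\la$ and $\mu$ with a bounded number of columns, depending linearly on digits $a_1,\dots,a_r$, such that $D^\la$ is a composition factor of a fixed iterated $i$-restriction of $D^\mu$ exactly when $p\nmid f(a_1,\dots,a_r)$. It follows that a submatrix of fixed size of the decomposition matrix detects the $\F_p$-points of the hypersurface $f=0$. In particular, there is no piecewise linear rule for decomposition numbers when $k\ge30$, and for one value of $k$ the branching multiplicities encode Hilbert's tenth problem.
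\end{abstract}

\maketitle

\section{Introduction}\label{SIntro}

Let $p$ be a prime. The simple $\F_p\Sym_n$-modules $D^\la$ are the heads of the Specht modules $S^\la$ labelled by the $p$-restricted partitions $\la$ of $n$. The main open problem about them has three equivalent forms. One may ask for their formal characters, for the decomposition numbers $d_{\nu\la}:=[S^\nu:D^\la]$, or for the \emph{branching multiplicities}
\[
[e_{i_1}\cdots e_{i_N}D^\mu:D^\la],
\]
where $e_i$ is the functor of $i$-restriction. In this paper we consider the problem for \emph{$k$-column partitions}, that is, those with $\la_1\le k$. The number $k$ is fixed, while $n$ and $p$ vary.

For $k=2$ the answer is known. James~\cite{J78} found the decomposition numbers, which are read off by comparing base $p$ digits, and Erdmann~\cite{E95} found generating functions for the dimensions. De Boeck, Evseev, Lyle and Speyer~\cite{BELS} described a set of standard tableaux whose graded character is that of $D^\la$. They view a tableau as a path on a line, and membership of their set depends on how the path meets the walls $mp^z-1$. They also showed that one natural way of extending this set to more columns fails. This leaves open the possibility that for each $k$ the answer is still controlled by linear conditions, with more walls and more cases.

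We prove that this is far from the truth: as $k$ grows, every polynomial congruence among the digits governs some branching multiplicity. Fix $r\ge1$. A \emph{linear family} assigns a $k$-column partition to each sufficiently large prime $p$ and each $\ba=(a_1,\dots,a_r)\in\{2,\dots,p-1\}^r$, in such a way that column $b$ has length
\[
c_b+p\,l_b(p,a_1,\dots,a_r).
\]
Here the integer $c_b$ and the affine-linear form $l_b$ (with rational coefficients) are independent of $p$ and $\ba$.

\begin{thm}\label{TMain}
Let $f\in\Z[X_1,\dots,X_r]$. There exist $k$, linear families $\la$ and $\mu$ of $k$-column partitions, and integers $i_1,\dots,i_N$ such that
\[
[e_{i_1}\cdots e_{i_N}D^{\mu}:D^{\la}]=
\begin{cases}
0&\text{if } f(\ba)\equiv0\pmod p;\\
1&\text{otherwise}
\end{cases}
\]
for all sufficiently large primes $p$ and all $\ba\in\{2,\dots,p-1\}^r$.
\end{thm}

All the data, including the lower bound on $p$, are constructed explicitly from $f$. For example, if $f=X_1^3-2$, then the multiplicity vanishes somewhere in the family if and only if $2$ is a cube modulo $p$, which is not a congruence condition on $p$. If $f=0$ is a Weierstrass equation of an elliptic curve $E$, then the number of zeros of the multiplicity differs from $|E(\F_p)|$ by a bounded amount. Thus Theorem~\ref{TMain} is a `Murphy's law' in the spirit of Vakil~\cite{V06}.

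The same phenomenon is visible in a bounded part of the decomposition matrix.

\begin{thm}\label{TDec}
Let $f\in\Z[X_1,\dots,X_r]$. There exist $k$, linear families $\nu_1,\dots,\nu_h$ of $k$-column partitions of a common size, and a column vector $c\in\Z^h$ with the following property. For all sufficiently large primes $p$ and all $\ba\in\{2,\dots,p-1\}^r$, the matrix $\mathbf D=(d_{\nu_i\nu_j})_{1\le i,j\le h}$ is invertible, and the first entry of $\mathbf D^{-1}c$ is zero if and only if $f(\ba)\equiv0\pmod p$.
\end{thm}

A subset of $\Z^m$ is \emph{semilinear} if it is a finite union of sets each defined by finitely many linear inequalities and linear congruences to fixed moduli. We say that the $k$-column decomposition numbers are \emph{piecewise linear} if for every $d\ge0$ there is a semilinear set $Y_d\subseteq\Z^{6k+1}$ such that the following holds for all large $p$. Whenever $\nu$ and $\la$ are $k$-column partitions of the same size with column lengths less than $p^3$, we have $d_{\nu\la}=d$ if and only if the tuple formed by $p$ and the base $p$ digits of the column lengths lies in $Y_d$. James's theorem shows that the $2$-column decomposition numbers are piecewise linear.

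\begin{corollary}\label{CMain}
\begin{enumerate}[(i)]
\item If $k\ge30$, then the $k$-column decomposition numbers are not piecewise linear.
\item There is a choice of $k$, $\la$, $\mu$ and $i_1,\dots,i_N$ as in Theorem~\ref{TMain} with the following property. For each $\ba\in\Z_{\ge2}^r$, the branching multiplicity takes a constant value $m(\ba)$ for all large $p$, but no algorithm can decide, given $a_1$, whether $m(\ba)=0$ for some $a_2,\dots,a_r$.
\end{enumerate}
\end{corollary}

We now describe related work. Tableau bases are known for some special simple modules with many columns, see~\cite{BNS}, and Kleshchev's branching rules~\cite{K05} give the socle of $e_iD^\mu$ for all $\mu$. By Schur--Weyl duality, the $k$-column decomposition numbers are Weyl multiplicities in tilting modules for $\GL_k$, see~\cite{D93}. So Theorem~\ref{TDec} is also a statement about the tilting characters of a single group. Riche and Williamson~\cite{RW18} expressed these characters, for $p>k$, through the $p$-canonical basis of an affine Weyl group. For $k=3$, Lusztig and Williamson~\cite{LW18} proposed a description of part of that basis in terms of billiards, which was corrected by Jensen~\cite{Je21}. Our results show that any such description valid for all $k$ has to accommodate arbitrary hypersurfaces over $\F_p$.

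The closest earlier result is Williamson's disproof of James's conjecture~\cite{W17}; see also~\cite{HW18}, and~\cite{S26} for the smallest counterexample for Hecke algebras. Williamson realises integers obtained from divided difference operators as intersection forms of rank one, spending a new strand on each multiplication by a variable. We borrow this idea in Section~\ref{SBranch}. In~\cite{W17}, each word in the operators yields one integer. The new ingredient here is a family of $3$-column configurations on which Jucys--Murphy elements act modulo $p$ in the ratio $u:-1:1-u$, where $u$ measures a difference of column lengths. As a result, a single word yields a polynomial in the column lengths. We then show that every polynomial can be obtained, up to invertible factors.

We point out two limitations. We do not produce a single decomposition number that jumps exactly along $f=0$. Also, our theorems concern the behaviour as $p$ varies; for fixed $p$, compare the periodicity results of Harman~\cite{H15}.

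\smallskip
The proofs use only classical results on Specht modules over $\Z_p$, which we recall in Section~\ref{SPrelim}. In Section~\ref{STriples} we calculate the decomposition numbers that provide the parameters. Section~\ref{SBranch} contains the main construction, which expresses certain branching multiplicities through divided differences. In Section~\ref{SCont} we obtain continuants from that construction and prove Theorem~\ref{TMain}. Theorem~\ref{TDec} and Corollary~\ref{CMain} are deduced in Section~\ref{SDec}.

For integers $a$ and $b$, the set $\{a,a+1,\dots,b\}$ is denoted by $[a,b]$, and $s_a$ is the transposition $(a,a+1)$. We write $v$ for the $p$-adic valuation.

\section{Specht modules and their bilinear forms}\label{SPrelim}

In this section $k\ge1$, and $p>\max(k,3)$ is a prime. As in~\cite{BELS,M99}, the Specht module $S^\nu_{\Z_p}$ is the cell module for the Murphy basis. It carries an invariant symmetric bilinear form $\langle\cdot,\cdot\rangle$, and $S^\nu$ is its reduction modulo $p$. Every $k$-column partition $\nu$ is $p$-restricted, so the quotient $D^\nu$ of $S^\nu$ by the radical of the form is simple.

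\subsection{Beads}
Let $\nu$ be a $k$-column partition, with column lengths $\nu'_1\ge\dots\ge\nu'_k\ge0$. We represent $\nu$ by $k$ \emph{beads}, where bead $b$ has \emph{position}
\[
\be_b(\nu):=\nu'_b+k-b .
\]
Bead $b'$ is \emph{higher} than bead $b$ if $b'<b$. A bead in position $pl+j$, with $j\in[0,p-1]$, has \emph{level} $l$ and lies on \emph{runner} $j$. For $k$-column partitions of the same size, we write $\nu\preceq\la$ if
\[
\be_1(\nu)+\dots+\be_c(\nu)\le\be_1(\la)+\dots+\be_c(\la)\qquad\text{for all }c\in[1,k].
\]

Part (i) of the next theorem combines the unitriangularity of the decomposition matrix with the classification of blocks, see~\cite{M99}. Part (ii) is Donkin's removal theorem~\cite{D85}.

\begin{thm}\label{TStandard}
Let $\nu$ be a $k$-column partition of $n$, and let $\la$ be a $p$-restricted partition of $n$.
\begin{enumerate}[(i)]
\item We have $d_{\nu\nu}=1$. If $d_{\nu\la}\ne0$, then $\la$ is a $k$-column partition, $\nu\preceq\la$, and $\nu$ and $\la$ have the same number of beads on each runner.
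\item Suppose that $\nu$ and $\la$ have the same number of nodes in their first $c$ columns. Then $d_{\nu\la}=d_{\nu^{\rm L}\la^{\rm L}}\,d_{\nu^{\rm R}\la^{\rm R}}$, where the superscript $\rm L$ denotes the partition formed by the first $c$ columns and $\rm R$ denotes the one formed by the other columns.
\end{enumerate}
\end{thm}

\subsection{The Jantzen--Schaper formula}
Fix a $k$-column partition $\la$ of $n$. If $S^\nu=S^\nu(0)\supseteq S^\nu(1)\supseteq\cdots$ is the Jantzen filtration, set
\[
J(\nu):=\sum_{i>0}[S^\nu(i):D^\la].
\]
For $\nu\ne\la$, the first term of this sum is $d_{\nu\la}$. Hence
\begin{equation}\label{EJd}
d_{\nu\la}=J(\nu)\qquad\text{whenever $\nu\ne\la$ and $J(\nu)\le1$.}
\end{equation}
If a sequence $\be\in\Z^k$ is obtained by applying a permutation $\rho$ to the bead positions of a partition $\kappa$ of $n$, set $d(\be):=\operatorname{sgn}(\rho)\,d_{\kappa\la}$. For all other $\be\in\Z^k$, set $d(\be):=0$. The Jantzen--Schaper formula (see~\cite{JM97} or~\cite[Chapter~5]{M99}) takes the following form.

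\begin{thm}\label{TJS}
If $\nu$ is a partition of $n$ with bead positions $\be_1>\dots>\be_k$, then
\[
J(\nu)=\sum_{b<c}\ \sum_{m\ge1}\big(v(\be_b-\be_c+m)-v(m)\big)\,d(\be_1,\dots,\be_b+m,\dots,\be_c-m,\dots,\be_k).
\]
\end{thm}

\subsection{Paths}\label{SSPaths}
Let $\mu$ be a $k$-column partition of $n+N$. A \emph{path} to $\mu$ is a sequence of partitions $\pi=(\pi(0),\dots,\pi(N))$ with $\pi(N)=\mu$, in which each term is obtained from the previous one by adding a node. So each step increases the position of one bead by $1$. The \emph{runner sequence} of $\pi$ lists the runners from which the beads move. If the positions before a step are $\be_1,\dots,\be_k$ and bead $b$ moves, the \emph{weight} of the step is
\begin{equation}\label{EWeight}
\prod_{b'<b}\frac{\be_{b'}-\be_b}{\be_{b'}-\be_b-1}.
\end{equation}
Let $\gamma_\pi$ be the product of the weights of the steps of $\pi$. For $m\in[1,N]$, set $x_m:=k-1-L_{n+m}$, where $L_{n+m}$ is the Jucys--Murphy element.

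The following description of the restriction of a Specht lattice goes back to James and Murphy~\cite{JMu79}.

\begin{prop}\label{PSemi}
There is an orthogonal decomposition $S^\mu_{\Q_p}=\bigoplus_\pi V_\pi$ into $\Q_p\Sym_n$-modules, indexed by the paths to $\mu$, with the following properties.
\begin{enumerate}[(i)]
\item The element $x_m$ acts on $V_\pi$ as the position vacated at step $m$.
\item The paths can be totally ordered so that, for each $\pi$, the projection of $S^\mu_{\Z_p}\cap\bigoplus_{\pi'\ge\pi}V_{\pi'}$ to $V_\pi$ is isomorphic to $S^{\pi(0)}_{\Z_p}$ with its form multiplied by $\gamma_\pi$.
\end{enumerate}
\end{prop}

\begin{proof}
By iteration, it is enough to take $N=1$. We use the Murphy basis $\{m_{\mathtt t}\}$ and the seminormal basis $\{f_{\mathtt t}\}$, see~\cite[\S3.3]{M99} and~\cite[\S2]{M04}. The $f_{\mathtt t}$ are orthogonal, the Jucys--Murphy elements act on them by contents, and $f_{\mathtt t}-m_{\mathtt t}$ is a combination of the $m_{\mathtt s}$ with $\mathtt s\vartriangleright\mathtt t$. Let $\bar{\mathtt t}$ be $\mathtt t$ with its last node removed, and let $V_\pi$ be spanned by the $f_{\mathtt t}$ for which $\bar{\mathtt t}$ has shape $\pi(0)$. Moving a bead from position $\be$ adds a node of content $k-1-\be$, which gives (i).

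If $c$ is the content of the last node of $\mathtt t$, then
\[
\frac{\langle f_{\mathtt t},f_{\mathtt t}\rangle}{\langle f_{\bar{\mathtt t}},f_{\bar{\mathtt t}}\rangle}=\frac{\prod_{c'}(c-c')}{\prod_{c''}(c-c'')},
\]
where $c'$ and $c''$ run over the contents of the addable and the removable nodes of $\mu$ below that node. In terms of beads this is~\eqref{EWeight}. By the branching rule~\cite[Proposition~6.1]{M99}, the $m_{\mathtt t}$ for which the shape of $\bar{\mathtt t}$ dominates $\pi(0)$ span a $\Z_p\Sym_n$-submodule. It maps onto $S^{\pi(0)}_{\Z_p}$, with $m_{\mathtt t}\mapsto m_{\bar{\mathtt t}}$ if $\bar{\mathtt t}$ has shape $\pi(0)$ and $m_{\mathtt t}\mapsto0$ otherwise. By unitriangularity, this map sends $f_{\mathtt t}\in V_\pi$ to $f_{\bar{\mathtt t}}$, and (ii) follows.
\end{proof}

For $\bj\in[0,p-1]^N$, let $1_{\bj}\in\Z_p[x_1,\dots,x_N]$ be the idempotent that acts on $V_\pi$ as $1$ if $\pi$ has runner sequence $\bj$ and as $0$ otherwise. As a module for $\Sym_n$,
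\begin{equation}\label{ERes}
1_{\bj}D^\mu=e_{i_1}\cdots e_{i_N}D^\mu,\qquad\text{where } i_m=k-1-j_m .
\end{equation}

As $p$ is odd, $D^\la$ contains a non-isotropic line. The orthogonal projection onto this line is an element of the semisimple quotient of $\F_p\Sym_n$, and it is fixed by the anti-involution $g\mapsto g^{-1}$. We lift it to a fixed element $a\in\Z_p\Sym_n$, and then to an idempotent $\eta\in\Z_p[a]$. Thus $\eta$ is self-adjoint on every Specht module, and $\dim\eta X=[X:D^\la]$ for every finite-dimensional $\F_p\Sym_n$-module $X$. Define
\[
\La_{\bj}:=\eta\,1_{\bj}\,S^\mu_{\Z_p},
\]
and let $\Pi_{\bj}$ be the set of paths $\pi$ to $\mu$ that have runner sequence $\bj$ and satisfy $d_{\pi(0)\la}\ne0$. We write $\det\La$ for the Gram determinant of a lattice $\La$.

\begin{lemma}\label{LLattice}
The multiplicity $[1_{\bj}D^\mu:D^\la]$ is the rank of the form on $\La_{\bj}/p\La_{\bj}$. If $d_{\pi(0)\la}=1$ for all $\pi\in\Pi_{\bj}$, then the following also hold.
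\begin{enumerate}[(i)]
\item The space $\Q_p\La_{\bj}$ is the orthogonal sum of the lines $\eta V_\pi$, for $\pi\in\Pi_{\bj}$.
\item For each $\pi\in\Pi_{\bj}$, there is an element of $\La_{\bj}$ whose component $\om$ in $\eta V_\pi$ satisfies $v(\langle\om,\om\rangle)=v(\gamma_\pi)+J(\pi(0))$.
\item We have $v(\det\La_{\bj})=\sum_{\pi\in\Pi_{\bj}}\big(v(\gamma_\pi)+J(\pi(0))\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lattice $\La_{\bj}$ is an orthogonal direct summand of $S^\mu_{\Z_p}$. So the rank of its form modulo $p$ is $\dim\eta1_{\bj}D^\mu$, which proves the first assertion. Similarly, $\eta S^\nu_{\Z_p}$ is an orthogonal direct summand of $S^\nu_{\Z_p}$ of rank $d_{\nu\la}$, and
\[
v(\det\eta S^\nu_{\Z_p})=\sum_{i>0}\dim\eta S^\nu(i)=J(\nu).
\]
Now apply $\eta1_{\bj}$ to Proposition~\ref{PSemi}. We obtain (i), together with a basis of $\La_{\bj}$ that is triangular with respect to the lines $\eta V_\pi$ and whose diagonal components are as in (ii). Part (iii) follows.
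\end{proof}

\begin{lemma}\label{LSwap}
Let $\pi$ and $\pi'$ be paths to $\mu$ that differ only in the order of steps $m$ and $m+1$, with the lower bead moving first in $\pi$. Suppose that their runner sequences $\bj$ and $\bj'$ are distinct, and let $\delta$ be the eigenvalue of $x_{m+1}-x_m$ on $V_\pi$. Then $\gamma_{\pi'}=(1-\delta^{-2})\gamma_\pi$. Moreover, $1_{\bj'}s_{n+m}$ maps $V_\pi$ to $V_{\pi'}$ and multiplies the form by $1-\delta^{-2}$.
\end{lemma}

\begin{proof}
Only one factor in~\eqref{EWeight} changes, and it changes from $\delta/(\delta-1)$ to $(\delta+1)/\delta$. If $\om\in V_\pi$, then Young's seminormal form gives $s_{n+m}\om=-\delta^{-1}\om+\om'$ with $\om'\in V_{\pi'}$. Here $\om'=1_{\bj'}s_{n+m}\om$. The last assertion follows because $s_{n+m}$ preserves the form and $V_\pi$ is orthogonal to $V_{\pi'}$.
\end{proof}

\section{Decomposition numbers for stacked triples of beads}\label{STriples}

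\subsection{Three columns}
For $u\in[2,p-1]$, we consider the triples
\[
\sT(u):=(up+p,\,2,\,1),\qquad \sA(u):=(up+2,\,p,\,1),\qquad \sB(u):=(up,\,p+1,\,2).
\]
If $\sX$ is a triple and $c\in\Z$, then $c+\sX$ is obtained by adding $c$ to each entry.

\begin{lemma}\label{LTriple}
Let $p>3$. Let $\la$ and $\nu$ be $3$-column partitions of the same size, with bead positions $c+\sT(u)$ and $c+\sX$ respectively. Suppose that the first entry of $\sX$ is at least $up$. Then $d_{\nu\la}=1$ if $\sX\in\{\sT(u),\sA(u),\sB(u)\}$, and $d_{\nu\la}=0$ otherwise. If $\sX=\sA(u)$, then $J(\nu)=1$.
\end{lemma}

\begin{proof}
We omit $c$ and $u$ from the notation. Suppose that $d(\sX)\ne0$. By Theorem~\ref{TStandard}(i), the entries of $\sX$ are congruent to $0,1,2$ in some order, the first is at most $up+p$, and the last is at least $1$. Their sum is $up+p+3$. So $\sX$ is one of
\[
\sT,\quad\sA,\quad\sB,\quad\sC:=(up+1,p,2),\quad\sC':=(up,p+2,1).
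\]
Every term of Theorem~\ref{TJS} for these triples again has an entry that is at least $up$, so only these five triples contribute. Since $v(up)=v(up-p)=1$, we get
\begin{align*}
J(\sA)&=d(\sT), & J(\sC)&=d(\sA)-d(\sT),\\
J(\sC')&=d(\sA)-d(\sT), & J(\sB)&=d(\sC)+d(\sC')+d(\sT).
\end{align*}
(The terms involving $\sT$ come from moving the first two beads by $p-2$, $p-1$, $p$ and $p$, for $\sA$, $\sC$, $\sC'$ and $\sB$ respectively. For $\sC$ and $\sB$ the last two entries must then be interchanged.) As $d(\sT)=1$, it follows from~\eqref{EJd} that $d(\sA)=J(\sA)=1$, then that $d(\sC)=d(\sC')=0$, and finally that $d(\sB)=1$.
\end{proof}

\subsection{Several triples}\label{SSStack}
Let $s\ge1$, $M\ge0$ and $k:=3s+M$, and assume that $p>\max(k,3)$. Fix $\bu=(u_1,\dots,u_s)\in[2,p-1]^s$ and runners $3s<\sigma_1<\dots<\sigma_M<p$. Set
\[
o_1:=M,\qquad o_{g+1}:=o_g+u_g+2 .
\]
Given \emph{states} $\sX_1,\dots,\sX_s\in\{\sT,\sA,\sB\}$, let $\nu(\sX_1,\dots,\sX_s)$ be the $k$-column partition with the following beads:
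\begin{itemize}
\item for each $g\in[1,s]$, a triple of \emph{main} beads in positions $po_g+3(s-g)+1+\sX_g(u_g)$;
\item for each $t\in[1,M]$, a \emph{spare} bead in position $p(M-t)+\sigma_t$.
\end{itemize}
So the beads fall into \emph{groups}. From highest to lowest, these are the triples $s,s-1,\dots,1$ and then the single spare beads $1,\dots,M$. The $k$ beads lie on distinct runners, and each group uses smaller runners than all the lower groups. We set
\[
\la:=\nu(\sT,\dots,\sT).
\]
The beads of any $k$-column partition are divided into groups in the same way. We say that the partition has \emph{standard levels} if spare bead $t$ has level $M-t$ for each $t$, and triple $g$ has levels
\[
(o_g+u_g+1,\,o_g,\,o_g)\qquad\text{or}\qquad(o_g+u_g,\,o_g+1,\,o_g)
\]
for each $g$. The first pattern is that of state $\sT$, and the second is that of states $\sA$ and $\sB$.

\begin{lemma}\label{LStack}
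Let $\nu$ be a partition of $|\la|$ with standard levels. Then $d_{\nu\la}=1$ if $\nu$ has the form $\nu(\sX_1,\dots,\sX_s)$, and $d_{\nu\la}=0$ otherwise. Moreover, $J(\nu(\sA,\dots,\sA))=s$.
\end{lemma}

\begin{proof}
Call $c$ a \emph{boundary} if beads $1,\dots,c$ form a union of groups. Suppose that $d_{\nu\la}\ne0$, so that $\nu$ and $\la$ occupy the same runners. At a boundary $c$, the first $c$ beads of $\nu$ and of $\la$ have the same sum of levels, and those of $\la$ lie on the $c$ smallest occupied runners. As $\nu\preceq\la$, those of $\nu$ lie on the same runners. Thus each group occupies the same runners in $\nu$ as in $\la$. For every $\nu$ with standard levels and this property, Theorem~\ref{TStandard}(ii) applies at all the boundaries. The first assertion now follows from Lemma~\ref{LTriple}.

Let $\nu=\nu(\sA,\dots,\sA)$, and consider a non-zero term in Theorem~\ref{TJS}. It corresponds to a partition $\kappa\preceq\la$. At each boundary $c$, the sum of the $c$ largest positions of $\kappa$ is at most the corresponding sum for $\la$, which equals that for $\nu$. Hence the two beads that move belong to the same triple, and neither passes a bead of another group. By Theorem~\ref{TStandard}(ii) and Lemma~\ref{LTriple}, the terms coming from each triple add up to $1$.
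\end{proof}

\section{Branching multiplicities and divided differences}\label{SBranch}

\subsection{The construction}\label{SSConstr}
Fix $s\ge1$. The group $\Sym_{3s}$ acts on $\Z[w_1,\dots,w_{3s}]$ by $\rho(w_i)=w_{\rho(i)}$, and the divided difference operators are
\[
\partial_i:=(w_i-w_{i+1})^{-1}(1-s_i)\qquad(1\le i<3s).
\]

\begin{defn}
An \emph{admissible polynomial} is a polynomial $G$ together with an expression $G=O_1O_2\cdots O_R(1)$, where each $O_m$ is either multiplication by $w_1$ or one of the $\partial_i$. Its \emph{degree} is the number of multiplications minus the number of divided differences. If $G$ has degree $s$ and $\bu\in\Z^s$, we let $\langle G\rangle_{\bu}\in\Z$ be the coefficient of $\eps_1\cdots\eps_s$ in the polynomial obtained from $G$ by the substitution
\begin{equation}\label{ESubst}
(w_{3g-2},\,w_{3g-1},\,w_{3g})\longmapsto\big(u_g\eps_g,\,-\eps_g,\,(1-u_g)\eps_g\big)\qquad(g\in[1,s]).
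\end{equation}
\end{defn}

Let $G=O_1\cdots O_R(1)$ be admissible of degree $s$, with $M$ multiplications. We define a runner sequence $\bj$ as a concatenation of \emph{rounds} $0,1,\dots,R$, followed by a \emph{tail}. Round $0$ is $(3s,3s-1,\dots,1)$. For $m\in[1,R]$, round $m$ is of one of two kinds.
\begin{enumerate}[(a)]
\item If $O_m=\partial_i$, then round $m$ is a \emph{meeting}. It is the sequence $(m+3s,m+3s-1,\dots,m+1)$ with its $i$th and $(i+1)$st entries interchanged.
\item If $O_m$ is the $t$th multiplication from the left, then round $m$ is a \emph{contact}. We set
\[
\sigma_t:=m+3s+1,\qquad \tau_t:=R+3s+M+2-t,
\]
and the round is
\[
(m+3s,\ \ \sigma_t,\ \ m+3s-1,\dots,m+1,\ \ \sigma_t+1,\dots,\tau_t-1).
\]
\end{enumerate}
The tail is the concatenation of the sequences $(R+3s+2-i,\dots,R+3s)$ for $i=2,\dots,3s$.

Let $p>R+3s+M+1$ be a prime, and let $\bu\in[2,p-1]^s$. Define $k=3s+M$ and $\la$ as in \S\ref{SSStack}, using the runners $\sigma_t$ from (b). Let $\mu$ be the $k$-column partition in which
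\begin{itemize}
\item all main beads lie on runner $R+3s+1$, and triple $g$ has levels $(o_g+u_g,\,o_g+1,\,o_g)$;
\item spare bead $t$ has level $M-t$ and lies on runner $\tau_t$.
\end{itemize}
Note that $k$ and $\bj$ depend on neither $p$ nor $\bu$.

\begin{thm}\label{TBranch}
The multiplicity $[1_{\bj}D^\mu:D^\la]$ is $0$ if $p$ divides $\langle G\rangle_{\bu}$, and is $1$ otherwise.
\end{thm}

\begin{Examp}
Let $s=1$ and $G=w_1$. Then $k=4$ and $\bj=(3,2,1,\ 4,5,3,2,\ 4,3,4)$. Writing $u=u_1$, the bead positions of $\la$ and $\mu$ are
\[
\big((u+2)p+1,\ p+3,\ p+2,\ 5\big)\qquad\text{and}\qquad\big((u+1)p+5,\ 2p+5,\ p+5,\ 6\big).
\]
The set $\Pi_{\bj}$ consists of two paths, which start at $\nu(\sA)$ and $\nu(\sB)$. We have $\langle G\rangle_u=u$, so the multiplicity is $1$.
\end{Examp}

\subsection{The relevant paths}\label{SSRelevant}
Let $\bj^\circ$ be obtained from $\bj$ by interchanging the first two entries of every contact. We first describe some paths with runner sequence $\bj$ or $\bj^\circ$. Start from $\nu(\sX_1,\dots,\sX_s)$ with all $\sX_g\in\{\sA,\sB\}$. The beads have distinct levels, so they never obstruct one another. Before round $m$, the main beads occupy the runners $m+1,\dots,m+3s$. We say that the one on runner $m+3s+1-i$ is in \emph{place} $i$, so place $1$ is at the front.

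In round $0$ and in a contact, every main bead moves one step and keeps its place. In the $t$th contact, we also let spare bead $t$ travel from runner $\sigma_t$ to runner $\tau_t$. It leaves runner $\sigma_t$ just after the bead in place $1$ arrives there in the case of $\bj$, and just before in the case of $\bj^\circ$. In a meeting with $O_m=\partial_i$, the bead in place $i+1$ moves onto the runner of the bead in place $i$. Then either of these two beads moves on and takes place $i$, while the other takes place $i+1$. The tail brings the beads in places $2,\dots,3s$, in that order, to the runner of the front bead. So, whatever choices are made, the path ends at $\mu$.

\begin{lemma}\label{LPaths}
The sets $\Pi_{\bj}$ and $\Pi_{\bj^\circ}$ consist precisely of the paths just described. Each of these paths satisfies $d_{\pi(0)\la}=1$.
\end{lemma}

\begin{proof}
The paths described satisfy $d_{\pi(0)\la}=1$ by Lemma~\ref{LStack}. Conversely, let $\pi$ lie in $\Pi_{\bj}$ or $\Pi_{\bj^\circ}$. All entries of $\bj$ are less than $p-1$, so no step changes a level. Hence $\pi(0)$ has the same levels as $\mu$, and Lemma~\ref{LStack} shows that $\pi(0)=\nu(\sX_1,\dots,\sX_s)$ with all $\sX_g\in\{\sA,\sB\}$.

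We claim that in the $t$th contact spare bead $t$ makes all the steps from the runners $\sigma_t,\dots,\tau_t-1$. Suppose that this holds for the earlier contacts. All other earlier steps are from runners less than $\sigma_t$, so spare bead $t$ is on runner $\sigma_t$ when the $t$th contact begins. No later entry of the runner sequence equals $\tau_t-1$, so this bead must reach runner $\tau_t$ during the contact. Each of $\sigma_t,\dots,\tau_t-1$ occurs once in the round, and the claim follows. The only other steps at which there is a choice of bead are those described in the meetings.
\end{proof}

Let $\pi^*\in\Pi_{\bj^\circ}$ be the path that starts at $\nu(\sA,\dots,\sA)$ and in which the higher bead moves on at every meeting. If round $m$ is a meeting, let $l_m^+>l_m^-$ be the levels of the two beads that meet in $\pi^*$, and set $\Delta_m:=p(l_m^+-l_m^-)$.

\begin{lemma}\label{LGamma}
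We have $v(\gamma_{\pi^*})=-2s-\sum_m v(\Delta_m)$, where the sum is over the meetings.
\end{lemma}

\begin{proof}
Consider two beads with levels $l^+>l^-$, and put $\Delta=p(l^+-l^-)$. By~\eqref{EWeight}, this pair contributes $v(\Delta)$ to $v(\gamma_{\pi^*})$ whenever the lower bead leaves the runner of the higher one. It contributes $-v(\Delta)$ whenever the lower bead arrives on that runner, and nothing otherwise. In a path with runner sequence $\bj^\circ$, a spare bead never leaves or enters a runner containing a higher bead. So only pairs of main beads contribute.

Between rounds, let $I$ be the sum of $v(\Delta)$ over the pairs of main beads in which the higher bead is in front of the lower one. Initially there are two such pairs in triple $g$, with level differences $u_g$ and $u_g-1$, and no others. So $I=2s$ at the start. If the higher bead is in front before meeting $m$, then the meeting contributes $-v(\Delta_m)$ and leaves $I$ unchanged. Otherwise, it contributes $0$ and increases $I$ by $v(\Delta_m)$. The tail contributes minus the final value of $I$. Adding these contributions gives the result.
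\end{proof}

\subsection{Operators on the lattice}
Write $\La:=\La_{\bj^\circ}$. For $m\in[0,R]$ and $i\in[1,3s]$, let $w_i^{(m)}$ be the operator on $\Q_p\La$ that acts on the line $\eta V_\pi$ as $p$ times the level of the bead in place $i$ after round $m$. Put $\bw^{(m)}:=(w_1^{(m)},\dots,w_{3s}^{(m)})$. A contact does not change $\bw^{(m)}$. If $O_m=\partial_i$, we write $y_m:=w_i^{(m)}$. In this case only places $i$ and $i+1$ are affected, and
\begin{equation}\label{EMeet}
w_{i+1}^{(m)}=w_i^{(m-1)}+w_{i+1}^{(m-1)}-y_m,\qquad
\big(y_m-w_i^{(m-1)}\big)\big(y_m-w_{i+1}^{(m-1)}\big)=0 .
\end{equation}
By Proposition~\ref{PSemi}(i), each $w_i^{(0)}$ and each $y_m$ acts as $x_b-j^\circ_b$ for a suitable step $b$. Hence all the $w_i^{(m)}$ preserve $\La$.

The beads in places $3g-2,3g-1,3g$ after round $0$ have levels $o_g+(u_g,0,1)$ in state $\sA$ and $o_g+(0,1,u_g)$ in state $\sB$. So the operator $\eps_g:=p(o_g+1)-w_{3g-1}^{(0)}$ preserves $\La$, and it acts as $p$ or $0$ according as triple $g$ starts in state $\sA$ or $\sB$. Therefore
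\begin{equation}\label{EInit}
\begin{gathered}
\eps_g^2=p\eps_g,\\
\big(w_{3g-2}^{(0)},w_{3g-1}^{(0)},w_{3g}^{(0)}\big)=p\,(o_g,\,o_g+1,\,o_g+u_g)+(u_g,\,-1,\,1-u_g)\,\eps_g .
\end{gathered}
\end{equation}
This is how the parameters $u_g$ survive reduction modulo $p$. Define
\[
E:=\prod_{\text{contacts }m}w_1^{(m)},\qquad
Z:=\eps_1\cdots\eps_s\prod_{\text{meetings }m}(y_m-p\,l_m^-).
\]

\begin{lemma}\label{LEZ}
We have $E=\langle G\rangle_{\bu}\,Z$ as operators on $\La/p\La$.
\end{lemma}

\begin{proof}
All operators in this proof act on $\La/p\La$. Let $N_m$ be the number of meetings among the rounds $1,\dots,m$. By~\eqref{EMeet} and~\eqref{EInit}, each $w_i^{(m)}$ is a linear form in the $s+N_m$ operators $\eps_g$ and $y_{m'}$ with $m'\le m$. The same equations give $\eps_g^2=0$, and they express $y_{m'}^2$ as a quadratic form that has degree at most one in $y_{m'}$ and otherwise involves only earlier operators. So a homogeneous polynomial in these $s+N_m$ operators is a combination of square-free monomials of the same degree. In particular,
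\begin{equation}\label{EVanish}
\text{it is zero if its degree exceeds } s+N_m .
\end{equation}

Set $G_m:=O_{m+1}\cdots O_R(1)$, and let $E_m$ be the product of $w_1^{(m')}$ over the contacts $m'\le m$. Then
\[
F_m:=E_m\,G_m(\bw^{(m)})
\]
is homogeneous of degree $s+N_m$, because $G$ has degree $s$. We have $F_R=E$, and $F_0=\langle G\rangle_{\bu}\,\eps_1\cdots\eps_s$ by~\eqref{ESubst} and~\eqref{EInit}.

If round $m$ is a contact, then $F_m=F_{m-1}$. Suppose that $O_m=\partial_i$. Then $G_m=H+w_iG_{m-1}$, where $H$ and $G_{m-1}=\partial_iG_m$ are both symmetric in $w_i$ and $w_{i+1}$. Such polynomials take the same value at $\bw^{(m)}$ as at $\bw^{(m-1)}$. Thus
\[
F_m=E_{m-1}H(\bw^{(m-1)})+y_mF_{m-1}.
\]
The first summand has degree $s+N_{m-1}+1$, so it vanishes by~\eqref{EVanish}. Hence $E=F_0\prod_m y_m$, as required.
\end{proof}

\begin{lemma}\label{LRankOne}
The bilinear form $(\om,\om')\mapsto\langle Z\om,\om'\rangle$ on $\La/p\La$ has rank $1$.
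\end{lemma}

\begin{proof}
Let $\pi\in\Pi_{\bj^\circ}$ be different from $\pi^*$. If some triple $g$ starts in state $\sB$, then $\eps_g$ annihilates $\eta V_\pi$. Otherwise, let $m$ be the first meeting at which $\pi$ and $\pi^*$ differ. Then $y_m-pl_m^-$ annihilates $\eta V_\pi$. So $Z$ is zero on every line other than $\eta V_{\pi^*}$, and the rank is at most $1$.

On that line, $Z$ acts as $p^s\prod_m\Delta_m$. Let $\om\in\La$ be the element given by Lemma~\ref{LLattice}(ii) for $\pi^*$. By Lemmas~\ref{LStack} and~\ref{LGamma},
\[
v(\langle Z\om,\om\rangle)=s+\sum_m v(\Delta_m)+v(\gamma_{\pi^*})+J(\nu(\sA,\dots,\sA))=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TBranch}]
By Lemma~\ref{LPaths}, interchanging the first two steps of every contact gives a bijection $\pi\mapsto\pi'$ from $\Pi_{\bj^\circ}$ to $\Pi_{\bj}$. In each of these pairs of steps, the lower bead moves first in $\pi$. If the $t$th contact is round $m$, the number $\delta$ of Lemma~\ref{LSwap} is the eigenvalue on $\eta V_\pi$ of
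\[
\delta_t:=w_1^{(m)}-p(M-t)-1 .
\]
The elements in Lemma~\ref{LSwap} preserve $S^\mu_{\Z_p}$ and commute with $\eta$. Composing them, we obtain a map $\varphi\colon\La\to\La_{\bj}$ such that
\[
\langle\varphi\om,\varphi\om'\rangle=\langle Q\om,\om'\rangle,\qquad\text{where }Q:=\prod_{t=1}^M(1-\delta_t^{-2}).
\]
Moreover, $Q$ acts on $\eta V_\pi$ as the non-zero scalar $\gamma_{\pi'}/\gamma_\pi$. So $\varphi\La$ is a sublattice of $\La_{\bj}$ of full rank, and Lemma~\ref{LLattice}(iii) gives
\[
v(\det\varphi\La)=v(\det\La)+\sum_\pi v(\gamma_{\pi'}/\gamma_\pi)=v(\det\La_{\bj}).
\]
Hence $\varphi\La=\La_{\bj}$. By Lemma~\ref{LLattice}, the multiplicity $[1_{\bj}D^\mu:D^\la]$ is therefore the rank of the form $\langle Q\om,\om'\rangle$ on $\La/p\La$.

All eigenvalues of $\delta_t$ are congruent to $-1$ modulo $p$, so $\delta_t$ and $\delta_t-1$ are invertible on $\La$. Since $1-\delta_t^{-2}=(\delta_t+1)(\delta_t-1)\delta_t^{-2}$, the rank is unchanged if we replace $Q$ by $\prod_t(\delta_t+1)$. This operator agrees with $E$ on $\La/p\La$. The theorem now follows from Lemmas~\ref{LEZ} and~\ref{LRankOne}.
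\end{proof}

\section{Continuants}\label{SCont}

It remains to find enough admissible polynomials. Let $\mathsf h_m$ and $\mathsf e_m$ denote the complete and the elementary symmetric polynomials.

\subsection{Two operations on admissible polynomials}

\begin{lemma}\label{LOps}
Let $G$ be admissible and symmetric in $w_1,\dots,w_c$, where $c\ge1$. Let $m\ge1$.
\begin{enumerate}[(i)]
\item The polynomial $\mathsf h_m(w_1,\dots,w_c)\,G$ is admissible, and its degree exceeds that of $G$ by $m$.
\item If $c+m\le3s$, then
\[
G':=\partial_{c+m-1}\cdots\partial_{c}\big(\mathsf h_m(w_1,\dots,w_c)\,G\big)
\]
is admissible of the same degree as $G$ and is symmetric in $w_1,\dots,w_{c-1}$. Suppose that $z_1,\dots,z_{3s}$ lie in a commutative ring and that $\mathsf e_i(z_1,\dots,z_{c+m-1})=0$ for all $i>0$. Then
\[
G'(z_1,\dots,z_{3s})=G(z_1,\dots,z_{c-1},\,z_{c+m},\,z_c,\dots,z_{c+m-1},\,z_{c+m+1},\dots,z_{3s}).
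\]
\end{enumerate}
Each of the two operations uses $c+m-1$ further multiplications.
\end{lemma}

\begin{proof}
Since $\partial_j\mathsf h_d(w_1,\dots,w_j)=\mathsf h_{d-1}(w_1,\dots,w_{j+1})$, we have
\[
\mathsf h_m(w_1,\dots,w_c)\,G=\partial_{c-1}\cdots\partial_1(w_1^{c+m-1}G).
\]
This proves everything except the last identity in (ii).

Write $\partial:=\partial_{c+m-1}\cdots\partial_c$. We have $\mathsf h_m(w_1,\dots,w_c)=\sum_{i=0}^m\mathsf h_i(w_1,\dots,w_{c-1})\,w_c^{m-i}$, and $\partial$ commutes with multiplication by $w_1,\dots,w_{c-1}$. The hypothesis implies that $\mathsf h_i(z_1,\dots,z_{c-1})=(-1)^i\mathsf e_i(z_c,\dots,z_{c+m-1})$. So $G'$ takes the same value at $(z_1,\dots,z_{3s})$ as the polynomial
\[
G'':=\sum_{i=0}^m(-1)^i\,\mathsf e_i(w_c,\dots,w_{c+m-1})\,\partial(w_c^{m-i}G).
\]
Expand $\partial=\sum_\rho q_\rho\,\rho$, where $\rho$ runs over the products of subwords of $\rho_0:=s_{c+m-1}\cdots s_c$ and the $q_\rho$ are rational functions. Then
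\[
G''=\sum_\rho q_\rho\,\rho(G)\prod_{i=c}^{c+m-1}(w_{\rho(c)}-w_i).
\]
If $\rho\ne\rho_0$, then $\rho(c)\in[c,c+m-1]$ and the product vanishes. On the other hand, $\rho_0(c)=c+m$ and $q_{\rho_0}=\prod_{i=c}^{c+m-1}(w_{c+m}-w_i)^{-1}$. Thus $G''=\rho_0(G)$, which is the required identity.
\end{proof}

The \emph{continuant} $K_s=K_s(t_1,\dots,t_{s-1})$ is defined by
\[
K_0=K_1=1,\qquad K_{j}=K_{j-1}+t_{j-1}K_{j-2}.
\]
Equivalently, it is the permanent of a tridiagonal matrix, namely the coefficient of $\xi_1\cdots\xi_s$ in
\begin{equation}\label{EPerm}
\ell_1\cdots\ell_s,\qquad\text{where }\ \ell_j:=t_{j-1}\xi_{j-1}+\xi_j+\xi_{j+1}\ \text{ and }\ \xi_0=\xi_{s+1}=0 .
\end{equation}
We obtain this permanent from a product of partial sums $w_1+\dots+w_c$. Hodges and Yin~\cite{HY26} use products of such sums to encode permanents in Schubert calculus.

\begin{prop}\label{PCont}
Let $s\ge2$ and $I\subseteq[1,s-1]$. There is an admissible polynomial $G$ of degree $s$ such that, for all $\bu\in\Z_{>0}^s$,
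\[
\langle G\rangle_{\bu}=u_1\cdots u_s\,K_s(t_1,\dots,t_{s-1}),\qquad\text{where }
t_g=\begin{cases}1-u_g^{-1}&\text{if }g\in I;\\ 1&\text{if }g\notin I.\end{cases}
\]
\end{prop}

\begin{proof}
We work in $\Q[\eps_1,\dots,\eps_s]/(\eps_1^2,\dots,\eps_s^2)$. Set
\[
(\xi_g,\xi'_g,\xi''_g):=\big(u_g\eps_g,\,-\eps_g,\,(1-u_g)\eps_g\big).
\]
The elementary symmetric polynomials of positive degree vanish on each such triple, and hence on any union of them. Consider the list $\bz:=(\xi_1,\xi_1',\xi_1'',\dots,\xi_s,\xi_s',\xi_s'')$ and its rearrangement
\[
\bz':=(\xi_1,\xi_2,\ \ \xi_3,\xi'_1,\xi''_1,\ \ \xi_4,\xi'_2,\xi''_2,\ \ \dots,\ \ \xi_{s+2},\xi'_s,\xi''_s),
\]
in which $\xi_{s+1}$ and $\xi_{s+2}$ are omitted. Each $\ell_j$ in~\eqref{EPerm} is the sum of the first $c_j$ entries of $\bz'$, for some $c_j$. Indeed, $c_1=2$. For $j\ge2$, we stop just after $\xi'_{j-1}$ if $j-1\in I$, and just before it otherwise.

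For $c\in[0,3s]$, let $\bz^{(c)}$ consist of the first $c$ entries of $\bz'$, followed by the other entries in the order in which they occur in $\bz$. By descending induction on $c$, we construct an admissible polynomial $P_c$ that is symmetric in $w_1,\dots,w_c$ and satisfies
\[
P_c(\bz^{(c)})=\prod_{j:\,c_j>c}\ell_j,
\]
with degree equal to the number of factors. Take $P_{3s}=1$. Given $P_c$ with $c\ge1$, first multiply it by $w_1+\dots+w_c$ once for each $j$ with $c_j=c$. This is allowed by Lemma~\ref{LOps}(i). Now suppose that the $c$th entry of $\bz'$ is entry number $c+m$ of $\bz^{(c-1)}$. If $m=0$, we have found $P_{c-1}$. If $m>0$, then this entry is some $\xi_g$, and the entries that precede it in $\bz^{(c-1)}$ are exactly those of the first $g-1$ triples. So Lemma~\ref{LOps}(ii) yields $P_{c-1}$.

The polynomial $G:=P_0$ does not depend on $\bu$, and $G(\bz)=\ell_1\cdots\ell_s=K_s\,\xi_1\cdots\xi_s$.
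\end{proof}

\begin{Examp}\label{ExConic}
Let $s=3$ and $I=\{1,2\}$. Then $K_3=1+t_1+t_2$, so
\[
\langle G\rangle_{\bu}=u_3\,(3u_1u_2-u_1-u_2).
\]
We have $(c_1,c_2,c_3)=(2,4,6)$, and Lemma~\ref{LOps}(ii) is used with $(c,m)=(3,4)$ and $(c,m)=(2,2)$. Hence $M=2+4+6+6+3=21$, and the partitions in Theorem~\ref{TBranch} have $k=30$ columns.
\end{Examp}

\subsection{Universality of continuants}
The next lemma encodes a polynomial as an entry of a product of elementary matrices, in the manner of Ben-Or and Cleve~\cite{BC92}. An approximate universality theorem for continuants is proved in~\cite{BIZ18}.

\begin{lemma}\label{LUniv}
For every $F\in\Z[T_1^{\pm1},\dots,T_r^{\pm1}]$, there exist $s\ge2$ and
\[
t_1,\dots,t_{s-1}\in\{1,-1,T_1^{\pm1},\dots,T_r^{\pm1}\}
\]
such that $K_s(t_1,\dots,t_{s-1})=2F$.
\end{lemma}

\begin{proof}
Set
\[
Y(t):=\begin{pmatrix}1&t\\1&0\end{pmatrix},\qquad U(t):=\begin{pmatrix}1&t\\0&1\end{pmatrix}.
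\]
For any $t_0$, the top left entry of $Y(t_{s-1})\cdots Y(t_1)Y(t_0)$ is $K_s(t_1,\dots,t_{s-1})$. Let $\Gamma$ be the monoid generated by the matrices $Y(t)$ for the permitted values of $t$. Since $Y(-1)^3=-1$, it contains $-1$ and $Y(-1)^{-1}$. So it contains $Y(-1)^{-1}Y(t)=\diag(1,-t)$, and hence $\diag(1,\theta)$ whenever $\pm\theta$ is a Laurent monomial. We have
\[
U(2)=-Y(1)\,Y(-1)^{-1}\diag(1,-1),\qquad U(2\theta)=\diag(1,\theta^{-1})\,U(2)\,\diag(1,\theta).
\]
Multiplying such matrices, we see that $U(2F)\in\Gamma$. The top left entry of $U(2F)\,Y(-1)^2$ is $2F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TMain}]
Choose $d\ge0$ such that
\[
F:=\prod_{i=1}^r(1-T_i)^d\cdot f\Big(\frac1{1-T_1},\dots,\frac1{1-T_r}\Big)
\]
lies in $\Z[T_1,\dots,T_r]$. Let $t_1,\dots,t_{s-1}$ be as in Lemma~\ref{LUniv}, and let $G$ be given by Proposition~\ref{PCont} for $I=\{g\mid t_g\ne1\}$. For a prime $p>R+3s+M+1$ and $\ba\in[2,p-1]^r$, define $\bu\in[2,p-1]^s$ by
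\[
u_g:=\begin{cases}
a_i&\text{if }t_g=T_i;\\
p+1-a_i&\text{if }t_g=T_i^{-1};\\
(p+1)/2&\text{if }t_g=-1;\\
2&\text{if }t_g=1\text{ or }g=s.
\end{cases}
\]
For each $g\in I$, the element $1-u_g^{-1}$ of $\F_p$ is the value of $t_g$ under the substitution $T_i\mapsto1-a_i^{-1}$. Therefore
\[
\langle G\rangle_{\bu}\equiv2\,u_1\cdots u_s\,(a_1\cdots a_r)^{-d}f(\ba)\pmod p .
\]
The $u_g$ and $o_g$ are affine-linear functions of $p$ and $\ba$, so the partitions $\la$ and $\mu$ of \S\ref{SSConstr} form linear families. The result follows from Theorem~\ref{TBranch} and~\eqref{ERes}.
\end{proof}

\section{Consequences for decomposition numbers}\label{SDec}

We return to the setting of \S\ref{SSConstr}, and assume that $p>k(R+3s+M+1)$. Let $\mathcal W$ be the set of $k$-column partitions that can be reached from one of the $3^s$ partitions $\nu(\sX_1,\dots,\sX_s)$ by a path with runner sequence $\bj$. For $\nu\in\mathcal W$, let $c_\nu$ be the number of such paths that end at $\nu$. Note that $\mu\in\mathcal W$.

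These paths preserve levels. So an element of $\mathcal W$ is specified by the runner of each bead and the level pattern of each triple. Two beads have the same level only if they are the lower two beads of a triple that starts in state $\sT$. Hence, with this labelling, the set $\mathcal W$ and the numbers $c_\nu$ are independent of $p$ and $\bu$.

\begin{prop}\label{PWindow}
Set $m_\kappa:=[1_{\bj}D^\kappa:D^\la]$. Then $(m_\kappa)_{\kappa\in\mathcal W}$ is the unique solution of the system
\begin{equation}\label{ESystem}
\sum_{\kappa\in\mathcal W}d_{\nu\kappa}\,m_\kappa=c_\nu\qquad(\nu\in\mathcal W).
\end{equation}
\end{prop}

\begin{proof}
Let $\nu\in\mathcal W$. Then $\nu$ has standard levels, so Proposition~\ref{PSemi} and Lemma~\ref{LStack} give $[1_{\bj}S^\nu:D^\la]=c_\nu$. Hence $c_\nu=\sum_\kappa d_{\nu\kappa}m_\kappa$, where the sum is over all $k$-column partitions $\kappa$ of $|\mu|$.

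Suppose that $d_{\nu\kappa}m_\kappa\ne0$. Then $\nu\preceq\kappa$, and there is a path to $\kappa$ with runner sequence $\bj$ from some $\kappa_0$ with $d_{\kappa_0\la}\ne0$. In particular, $\kappa_0\preceq\la$. By Theorem~\ref{TStandard}(i) and our assumption on $p$, in each of these partitions the runners of the beads add up to less than $p$. So the relation $\preceq$ between them implies the corresponding inequalities between partial sums of levels. As $\kappa$ and $\kappa_0$ have the same levels, each partial sum of the levels of $\kappa_0$ lies between those of $\nu$ and $\la$. The latter two differ by at most $1$, and only at the first bead of a triple. Thus $\kappa_0$ has standard levels, and $\kappa\in\mathcal W$ by Lemma~\ref{LStack}.

This proves~\eqref{ESystem}. The solution is unique because the matrix of the system is unitriangular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TDec}]
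Take $G$ and $\bu$ as in the proof of Theorem~\ref{TMain}. The elements of $\mathcal W$ form linear families $\nu_1=\mu,\nu_2,\dots,\nu_h$. Let $c=(c_{\nu_i})_i$. By Proposition~\ref{PWindow}, the first entry of $\mathbf D^{-1}c$ is $m_\mu$, which is the multiplicity in Theorem~\ref{TMain}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CMain}]
(i) It is enough to treat $k=30$. Take $G$ as in Example~\ref{ExConic}, and let $\bu=(a_1,a_2,2)$. By Theorem~\ref{TBranch}, we have $m_\mu=0$ if and only if $(a_1,a_2)$ lies in
\[
H_p:=\{(a_1,a_2)\in[2,p-1]^2\mid(3a_1-1)(3a_2-1)\equiv1\pmod p\}.
\]
By Proposition~\ref{PWindow}, this happens if and only if~\eqref{ESystem} has an integer solution with $m_\mu=0$ and $0\le m_\kappa\le c_\kappa$ for all $\kappa$. This is a finite union of conditions, each of which prescribes the values of some of the $d_{\nu\kappa}$.

Suppose that the $30$-column decomposition numbers are piecewise linear. In a linear family we have $l_b=O(p)$, so there are only finitely many possibilities for the carries in base $p$. Hence the digits of the column lengths are functions of $(p,\ba)$ with semilinear graphs. It follows that there is a semilinear subset of $\Z^3$ whose fibre over every large prime $p$ is $H_p$. So, for some fixed $q\ge1$, the set $H_p$ is a union of boundedly many pieces, each the intersection of a convex set with a coset of $q\Z^2$.

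Since $|H_p|\ge p-5$, one piece has at least five points when $p$ is large. Two of these are congruent modulo $2q\Z^2$, and their midpoint lies in the same piece. This gives three distinct collinear points on a non-degenerate conic over $\F_p$, which is impossible.

(ii) By the theorem of Davis, Putnam, Robinson and Matiyasevich~\cite{Ma93}, there is a polynomial $f$ for which no algorithm can decide, given $a_1\ge2$, whether $f(\ba)=0$ for some $a_2,\dots,a_r\ge2$. Apply Theorem~\ref{TMain} to $f$. For fixed $\ba$ and large $p$, the multiplicity is $0$ if $f(\ba)=0$ in $\Z$, and is $1$ otherwise.
\end{proof}

\begin{Remark}
We have not tried to minimise the number of columns in Corollary~\ref{CMain}(i). We also do not know whether every hypersurface is the exact jump locus of a single decomposition number in a linear family.
\end{Remark}

\end{document}
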